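\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{\mathscr O}
\newcommand{\tO}{\widetilde{\mathscr O}}
\newcommand{\cA}{\mathscr A}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Cohb}{\mathrm{Coh}^{\mathrm b}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sHom}{\mathscr{H}\!om}
\newcommand{\Supp}{\operatorname{Supp}}
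\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Cl}{\mathrm{Cl}}

\title[The Grothendieck group detects algebraicity]{The Grothendieck group detects algebraicity of analytic varieties and formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We show that algebraicity of a proper analytic space is detected by the Grothendieck group $G_0$ of its coherent sheaves. A compact complex space, or a proper rigid analytic space in characteristic zero, is algebraizable if and only if $G_0\otimes\Q$ is spanned by the objects of a countably generated thick subcategory. No smoothness or K\"ahler assumption is made. Over the complex numbers the abstract group suffices: a compact complex space $X$ is algebraizable if and only if $G_0(X)/2$ is countable. It follows that a smooth proper analytic variety is algebraizable exactly when the noncommutative motive of its category of perfect complexes is dualizable. We also obtain an algebraization theorem for formal schemes.

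\tableofcontents

\section*{Introduction}

The category $\Perf(X)$ of perfect complexes on a smooth proper algebraic variety is smooth and proper in the sense of Kontsevich. To\"en and Vaqui\'e \cite{TV} proved that this property characterizes the algebraizable manifolds among compact complex manifolds. Montagnani \cite{Mon25} established the same criterion for rigid analytic varieties and formal schemes. Both proofs use the whole dg category: smoothness makes its moduli stack of objects algebraic, and $X$ is found inside the corresponding moduli space.

One would like to know how deep the difference between the algebraic and the analytic theory goes. In practice a category is often studied through its localizing invariants, such as algebraic $K$-theory, and these forget a great deal. For example, every category with countable direct sums has zero $K$-theory. So the results above leave open the possibility that $\Perf(X)$, for some non-algebraic $X$, has the same localizing invariants as an algebraic variety. We prove that this never happens, and that the obstruction is already visible in the Grothendieck group.

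We treat complex spaces and rigid analytic spaces in characteristic $0$ together. For a proper analytic space $X$, let $\Cohb(X)$ be the derived category of complexes of $\cO_X$-modules with bounded coherent cohomology, and let $G_0(X)=K_0(\Coh(X))$ be its Grothendieck group. If $X$ is smooth, then $\Cohb(X)=\Perf(X)$ and $G_0(X)=K_0(X)$.

\begin{definition}
We say that $G_0(X)$ is \emph{of countable type} if there is a countable set $S$ of objects of $\Cohb(X)$ such that $G_0(X)\otimes\Q$ is spanned by the classes of objects in the thick subcategory $\langle S\rangle$ generated by $S$.
\end{definition}

This holds if $G_0(X)$ has countable rank, but it is much weaker, since $\langle S\rangle$ usually has uncountably many isomorphism classes of objects. It asks only for identities between classes, and does not require any given sheaf to belong to $\langle S\rangle$. Our main result is the following.

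\begin{theorem}[Theorem \ref{thm:main}]
Let $X$ be a compact complex space, or a proper rigid analytic space over a field of characteristic $0$. Then $X$ is the analytification of a proper algebraic space if and only if $G_0(X)$ is of countable type.
\end{theorem}

For complex spaces the category can be removed from the statement altogether.

\begin{theorem}[Theorem \ref{thm:complex}]
Let $X$ be a compact complex space and let $n\geq 2$. Then $X$ is algebraizable if and only if $G_0(X)/n$ is countable.
\end{theorem}

In particular, if two compact complex spaces have Grothendieck groups which are isomorphic as abstract groups, then either both are algebraic or neither is. Hodge numbers and topological $K$-theory do not have this property, as K3 surfaces show.

For smooth $X$ we deduce that algebraicity is a property of the noncommutative motive. It can also be tested by a single relation in $K_0(X\times X)$.

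\begin{theorem}[Theorem \ref{thm:motive}]
For a smooth proper analytic space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ is algebraizable.
\item The localizing motive of $\Perf(X)$ is dualizable.
\item A nonzero multiple of $[\cO_\Delta]\in K_0(X\times X)$ is the class of an object in the thick subcategory generated by the external products $E\boxtimes E'$ of perfect complexes.
\end{enumerate}
\end{theorem}

Finally, let $\cO_k$ be a complete discrete valuation ring with fraction field of characteristic $0$.

\begin{theorem}[Theorem \ref{thm:formal}]
Let $\mathfrak X$ be a flat proper formal scheme over $\cO_k$ with smooth generic fiber. If $G_0(\mathfrak X)$ is of countable type, then $\mathfrak X$ is algebraizable.
\end{theorem}

The central step is a rigidity statement for abelian categories of sheaves (Theorem \ref{thm:rigidity}). Consider a full subcategory of $\Coh(X)$ which contains $\cO_X$ and is closed under kernels, cokernels, extensions, $\otimes$, $\sHom$ and normalization of supports. We prove that if it spans $G_0(X)\otimes\Q$, then it is all of $\Coh(X)$.

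The proof is a descending induction on the dimension of supports. The difficulty is that a coherent sheaf on a non-algebraic space need not have any nonzero meromorphic section. Sheaves modulo torsion therefore do not form a category of vector spaces, and Chern classes need not be represented by cycles. We use determinants to control the meromorphic maps and the subobjects in these quotient categories. Quillen's localization sequence then carries the information from one dimension to the next.

Section \ref{sec:families} shows that every countable set of sheaves lies in a subcategory of this kind whose objects are parametrized by countably many projective schemes. Section \ref{sec:rigidity} proves the rigidity statement. In Section \ref{sec:main} we combine the two, and conclude that the points of $X$ are themselves parametrized algebraically.

\subsubsection*{Relation to other works.}
The closest results are those of \cite{TV} and \cite{Mon25}. A smooth and proper category has a dualizable motive, so Theorem \ref{thm:motive} contains their criteria for analytic varieties. Our proof is independent of theirs and uses no moduli of complexes. In the formal setting we use a proposition of \cite{Mon25} to pass from the generic fiber to the formal scheme. Bondal and Van den Bergh \cite{BVdB} had earlier shown that the derived category of a compact complex surface without curves is not saturated. In a complementary direction, \cite{Mon26} shows that the larger category of nuclear sheaves on a smooth proper rigid variety is internally smooth even when the variety is not algebraic.

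The idea of deducing geometry from the smallness of a group of cycles, or from a decomposition of the diagonal, goes back to Mumford \cite{Mum} and to Bloch and Srinivas \cite{BS}. Algebraicity criteria in terms of compact families of cycles are due to Campana \cite{Cam}. Theorem \ref{thm:rigidity} is reminiscent of Thomason's classification of dense subcategories by subgroups of $K_0$ \cite{Tho}, but it assumes no density.

We prove the criterion in terms of $G_0(X)/n$ only for complex spaces. Its proof uses the Picard variety and the finite generation of the N\'eron--Severi group. For rigid spaces, the corresponding results of \cite{HL} assume a semistable model.

\subsubsection*{Notations and conventions}
The base field $k$ is either $\C$ with its usual absolute value, or a complete nontrivially valued non-Archimedean field of characteristic $0$. An \emph{analytic space} is a complex space in the first case and a rigid analytic space in the second. Points are classical points. The letter $X$ denotes a proper analytic space, possibly singular or non-reduced. We identify projective schemes with their analytifications.

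A \emph{subvariety} $W\subset X$ is an irreducible closed analytic subset with its reduced structure. We write $\nu\colon\widetilde W\to W$ for its normalization and $\tO_W=\nu_*\cO_{\widetilde W}$; see \cite{GR,Con99}. Sheaves on $W$ or $\widetilde W$ are regarded as sheaves on $X$ by direct image. The ideal of a closed analytic subset $D\subset X$ is $I_D$. Functors are underived unless they are marked with $R$ or $L$.

We use the following known results.
\begin{enumerate}
\item[(F1)] Higher direct images under proper maps preserve coherence, and proper maps send closed analytic subsets to closed analytic subsets \cite{GR,Kie}. GAGA holds for proper algebraic spaces \cite{PY}.
\item[(F2)] Reduced proper analytic spaces have resolutions of singularities \cite{Tem}.
\item[(F3)] Let $Y\to T$ be a map of proper analytic spaces with $T$ reduced. A coherent sheaf on $Y$ is flat over a dense Zariski open subset of $T$ \cite{Fri,Duc}. If $Y$ is smooth, the map is smooth over such a subset (Sard's theorem, and \cite{BH}).
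\item[(F4)] On a normal analytic space, sections of a reflexive coherent sheaf extend uniquely across closed analytic subsets of codimension at least $2$ \cite{GR,Lut}.
\item[(F5)] A proper analytic space is the analytification of a proper algebraic space if and only if it is \emph{Moishezon} \cite{Art,Con10}. This means that for each irreducible component $W$, the field $\mathscr M(W)$ of meromorphic functions has the largest possible transcendence degree, namely $\dim W$.
\end{enumerate}

\section{Algebraic families of coherent sheaves}\label{sec:families}

In this section we introduce the subcategories of $\Coh(X)$ used in the proof. We then show that the operations defining them can be carried out in algebraic families.

\subsection{Closed classes}

\begin{definition}\label{def:closed}
A \emph{closed class} is a strictly full subcategory $\cA\subset\Coh(X)$ such that:
\begin{enumerate}
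\item $\cA$ contains $\cO_X$ and is closed under kernels, cokernels and extensions;
\item $\cA$ is closed under $\otimes$ and $\sHom$;
\item if $F\in\cA$ and $W$ is an irreducible component of $\Supp F$, then $\tO_W\in\cA$.
\end{enumerate}
Once $\cA$ is fixed, we call its objects \emph{tame}. A subvariety $W$ is \emph{tame} if $\cO_W$ is tame.
\end{definition}

The following properties will be used without further reference.

\begin{lemma}\label{lem:elementary}
Let $\cA$ be a closed class.
\begin{enumerate}
\item Images of maps between tame sheaves are tame. So are direct summands and exterior powers of tame sheaves.
\item The irreducible components of the support of a tame sheaf are tame.
\item If $D$ is a finite union of tame subvarieties and $F$ is tame, then $I_D^nF$ is tame.
\item Every coherent sheaf $F$ has a finite filtration in which each quotient is an $\cO_W$-module for some irreducible component $W$ of $\Supp F$. If $F$ is tame, the quotients can be taken tame.
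\item If $W$ and $F$ are tame, then $F^*:=\sHom(F,\tO_W)$ is a tame reflexive sheaf on $\widetilde W$.
\end{enumerate}
\end{lemma}

\begin{proof}
An image is the kernel of a cokernel, a summand is the image of an idempotent, and $\Lambda^rF$ is a summand of $F^{\otimes r}$. This gives (1). For (2), the sheaf $\cO_W$ is the image of $\cO_X\to\tO_W$. For (3), the ideal $I_D$ is the kernel of a map $\cO_X\to\bigoplus\cO_W$, and $I_D^nF$ is the image of $I_D^{\otimes n}\otimes F\to F$. For (4), some product of the ideals $I_W$ annihilates $F$, and we filter $F$ by the partial products. Finally, $F^*$ is the dual of $\nu^*F$, which gives (5).
\end{proof}

Note also that an $\cO_X$-linear map from a coherent $\tO_W$-module to a torsion-free one is $\tO_W$-linear, because it is so on a dense Zariski open set. Thus $\sHom$ between such modules can be formed over either sheaf of rings.

\subsection{Bounded sets of sheaves}

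\begin{definition}
A \emph{family} is a pair $(T,\cF)$, where $T$ is a projective $k$-scheme and $\cF$ is a coherent sheaf on $X\times T$. Its \emph{members} are the sheaves isomorphic to $\cF_t=\cF|_{X\times\{t\}}$ for some $t\in T(k)$. A set of coherent sheaves is \emph{bounded} if it consists of members of a single family. A closed class is \emph{algebraically parametrized} if its objects are exactly the members of countably many families.
\end{definition}

No flatness is required. Finite unions of bounded sets are bounded.

\begin{lemma}\label{lem:bounded}
Let $F$ and $G$ range over a bounded set. Then the following sets are bounded:
\begin{enumerate}
\item the sheaves $F\otimes G$ and $\sHom(F,G)$;
\item the kernels and cokernels of all maps $F\to G$, and all extensions of $F$ by $G$;
\item the sheaves $\tO_W$, for $W$ an irreducible component of $\Supp F$.
\end{enumerate}
\end{lemma}

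\begin{proof}
Taking a product of parameter schemes, we may write $F=\cF_t$ and $G=\cG_t$ for two families over the same $T$. By Noetherian induction we may assume that $T$ is integral, and it suffices to treat the points $t\in U(k)$ for some nonempty open $U\subset T$. We take $U$ smooth. By (F3) we may shrink it so that any finite collection of coherent sheaves, including $\cF$ and $\cG$, is flat over $U$.

For $t\in U(k)$ the sheaf $k(t)$ is perfect on $T$, of Tor-dimension $\dim T$. Hence $-\otimes^L_{\cO_T}k(t)$ commutes with derived direct images and with $R\sHom(\cF,-)$. Moreover, let $K$ be a complex in degrees $\geq0$ whose cohomology sheaves in degrees $\leq\dim T+2$ are flat over $U$. Then
\begin{equation}\label{eq:bc}
\cH^i\big(K\otimes^L k(t)\big)=\cH^i(K)\otimes k(t)\qquad\text{for } i=0,1.
\end{equation}

(1) The case of $F\otimes G$ is clear. Applying \eqref{eq:bc} to $K=R\sHom(\cF,\cG)$ gives $\sHom(\cF_t,\cG_t)=\sHom(\cF,\cG)_t$.

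(2) First let $u$ be a map between two families over the same projective scheme. The sheaves $\operatorname{coker}(u_s)$ are members of the family $\operatorname{coker}u$. Wherever the target and the cokernel of $u$ are flat, we have $\ker(u_s)=(\ker u)_s$. By Noetherian induction the kernels also form a bounded set.

Now let $p\colon X\times T\to T$ be the projection and put $K=Rp_*R\sHom(\cF,\cG)$. Its cohomology sheaves are coherent. By \eqref{eq:bc}, after shrinking $U$,
\[
\Ext^i(\cF_t,\cG_t)=\cH^i(K)\otimes k(t)\qquad\text{for } i=0,1.
\]
Fix $i\in\{0,1\}$. By GAGA and Serre's theorems we can choose $m$ such that $\cH^i(K)(m)$ is globally generated and $H^2(T,\cH^0(K)(m))=0$. The finite-dimensional space $E=\Ext^i_{X\times T}(\cF,\cG(m))$ then surjects onto $H^0(T,\cH^i(K)(m))$. Hence it surjects onto $\Ext^i(\cF_t,\cG_t)$ for every $t\in U(k)$.

Let $P$ be the projective space of lines in $E\oplus k$. On $X\times T\times P$ there is a tautological class in $\Ext^i(\cF\boxtimes\cO_P,\cG(m)\boxtimes\cO_P(1))$. Its restriction over $(t,[e:1])$ is $e_t$, up to a nonzero scalar. For $i=0$ we conclude by the first paragraph of this step. For $i=1$ the class defines an extension, which stays exact on restriction to points over $U$ because $\cF$ is flat there. Its middle term is the required family.

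(3) Let $Y=\Supp\cF$ with its reduced structure. Let $\rho\colon\widehat Y\to Y$ be a resolution, which is an isomorphism over a dense Zariski open subset $Y^\circ$. Put $Z=\widehat Y\setminus\rho^{-1}(Y^\circ)$. Shrink $U$ so that $\widehat Y$ is smooth over $U$, and so that $\cO_Z$ and the sheaves $R^i\rho_*\cO_{\widehat Y}$ are flat over $U$.

By the dimension formula for flat maps, $Z_t$ is nowhere dense in $\widehat Y_t$. Thus $\rho_t$ is a resolution of $(Y_t)_{\mathrm{red}}=\Supp\cF_t$. By \eqref{eq:bc},
\[
(\rho_*\cO_{\widehat Y})_t=\rho_{t*}\cO_{\widehat Y_t}=\bigoplus_W\tO_W,
\]
where $W$ runs over the irreducible components of $\Supp\cF_t$. So these direct sums form a bounded set. Their summands are kernels of endomorphisms, and we apply (2).
\end{proof}

\begin{proposition}\label{prop:closure}
Let $S$ be a countable set of objects of $\Cohb(X)$. There is an algebraically parametrized closed class which contains the cohomology sheaves of all objects of $\langle S\rangle$.
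\end{proposition}

\begin{proof}
Let $F_1,F_2,\dots$ be a list of the cohomology sheaves of the objects of $S$. Let $\Phi_0$ be the family over a point given by $\cO_X$. By Lemma \ref{lem:bounded} we can choose inductively a family $\Phi_r$ whose members include $F_r$, the members of $\Phi_{r-1}$, and all sheaves obtained from members of $\Phi_{r-1}$ by one operation of Definition \ref{def:closed}.

The members of all the $\Phi_r$ form a closed class $\cA$. By the long exact cohomology sequence, the complexes with cohomology in $\cA$ form a thick subcategory of $\Cohb(X)$. It contains $S$.
\end{proof}

\section{Closed classes and the Grothendieck group}\label{sec:rigidity}

We fix a closed class $\cA$. Let $N(\cA)$ be the quotient of $G_0(X)$ by the subgroup generated by the classes of tame sheaves. This section is devoted to the following theorem.

\begin{theorem}\label{thm:rigidity}
We have $\cA=\Coh(X)$ in each of the following cases:
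\begin{enumerate}
\item[(a)] $N(\cA)$ is a torsion group;
\item[(b)] $X$ is a complex space, $\cA$ is algebraically parametrized, and $\Hom(N(\cA),\Z)=0$.
\end{enumerate}
\end{theorem}

In \S\ref{sub:filtration} we show that $N(\cA)$ can be computed on sheaves of small dimension, once $\cA$ is known to be large enough in the higher dimensions. In \S\ref{sub:det} we construct a determinant and explain what follows when it takes torsion values. The additional argument needed in case (b) is in \S\ref{sub:picard}, and the induction is carried out in \S\ref{sub:induction}.

\subsection{The filtration by dimension of support}\label{sub:filtration}

Let $\Coh_i\subset\Coh(X)$ be the subcategory of sheaves with support of dimension at most $i$. Put
\[
\cA_i=\cA\cap\Coh_i,\qquad \cQ_i=\Coh_i/\Coh_{i-1},\qquad N_i=\operatorname{coker}\big(K_0(\cA_i)\to K_0(\Coh_i)\big).
\]
Thus $N_{\dim X}=N(\cA)$.

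The sum of the generic lengths along the $i$-dimensional components of the support is additive on $\cQ_i$, and is positive on nonzero objects. So every object of $\cQ_i$ has finite length. By Lemma \ref{lem:elementary}(4), every simple object is represented by an $\cO_W$-module for a unique subvariety $W$ of dimension $i$. A complex of $\cO_W$-modules is exact in $\cQ_i$ if and only if it is exact on a dense Zariski open subset of $W$.

\begin{lemma}\label{lem:poles}
Let $W$ be a tame subvariety of dimension $i\geq1$, all of whose subvarieties of dimension $i-1$ are tame. Let $F$ and $G$ be tame $\cO_W$-modules. Then every morphism $F\to G$ in $\cQ_i$ is represented by a diagram of tame $\cO_W$-modules
\[
F\longleftarrow F_1\longrightarrow G_1\longleftarrow G
\]
whose outer arrows are isomorphisms in $\cQ_i$.
\end{lemma}

\begin{proof}
Take $G_1=G^{**}$. Since $G_1$ is torsion-free, the given morphism is represented by a map $F'\to G_1$, where $F'\subset F$ and $F/F'\in\Coh_{i-1}$. Write $\Supp(F/F')=D\cup Z$, where $D$ is a union of subvarieties of dimension $i-1$ and $\dim Z\leq i-2$.

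For large $n$, the tame sheaf $F_1=I_D^nF$ is contained in $F'$ away from $Z$. We obtain a section of the reflexive sheaf $\sHom(F_1,G_1)$ over $\widetilde W\setminus\nu^{-1}(Z)$. It extends to $\widetilde W$ by (F4).
\end{proof}

\begin{proposition}\label{prop:levels}
Let $i\geq1$. Assume that all subvarieties of dimensions $i$ and $i-1$ are tame, and that every simple object of $\cQ_i$ is represented by a tame sheaf. Then $N_{i-1}\to N_i$ is an isomorphism.
\end{proposition}

\begin{proof}
Put $\cQ_i'=\cA_i/\cA_{i-1}$. The exact functor $\cQ'_i\to\cQ_i$ kills no nonzero object. So it is faithful and conservative, and the objects of $\cQ_i'$ have finite length. In particular, a tame sheaf which is simple in $\cQ_i$ is simple in $\cQ'_i$. By Lemma \ref{lem:elementary}(4), every simple object of either category is represented by a tame $\cO_W$-module, for some $W$ of dimension $i$. By Lemma \ref{lem:poles}, the functor is fully faithful on such modules.

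Let $F$ be a tame $\cO_W$-module which is simple in $\cQ'_i$. Choose a simple subobject of $F$ in $\cQ_i$, represented by a tame $\cO_W$-module. Its inclusion into $F$ comes from a nonzero morphism of $\cQ'_i$, which must be an epimorphism. Hence $F$ is simple in $\cQ_i$.

The two categories therefore have equivalent subcategories of semisimple objects. By d\'evissage \cite[\S5]{Qui}, the map $K_*(\cQ'_i)\to K_*(\cQ_i)$ is an isomorphism. The localization theorem \cite[\S5]{Qui} gives a commutative diagram with exact rows:
\[
\begin{tikzcd}[column sep=small]
K_1(\cQ'_i)\arrow[r]\arrow[d,"\simeq"]&K_0(\cA_{i-1})\arrow[r]\arrow[d]&K_0(\cA_i)\arrow[r]\arrow[d]&K_0(\cQ'_i)\arrow[r]\arrow[d,"\simeq"]&0\\
K_1(\cQ_i)\arrow[r]&K_0(\Coh_{i-1})\arrow[r]&K_0(\Coh_i)\arrow[r]&K_0(\cQ_i)\arrow[r]&0.
\end{tikzcd}
\]
A diagram chase identifies the cokernels of the two middle vertical maps.
\end{proof}

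\subsection{The determinant}\label{sub:det}

In this subsection and the next, we fix $j\geq1$ and assume that \emph{all subvarieties of $X$ of dimension $j$ are tame}. Let $W$ be one of them.

Let $\Cl(W)$ be the group of isomorphism classes of reflexive sheaves of rank one on $\widetilde W$. We write its product, the reflexive hull of the tensor product, as $L\cdot L'$. A Weil divisor $E$ on $\widetilde W$ defines an element $\cO(E)$, but in general not every element has this form. The tame elements form a subgroup, because $L^{-1}\cdot L'=\sHom(L,L')$.

\begin{definition}
A prime divisor $E\subset\widetilde W$ is \emph{tame} if $\nu(E)$ is tame. Let $\Cl^{\mathrm t}(W)\subset\Cl(W)$ be the subgroup of elements $M(E)$, where $M\in\Cl(W)$ is tame and $E$ is an integral combination of tame prime divisors. We put
\[
P(W)=\Cl(W)/\Cl^{\mathrm t}(W).
\]
\end{definition}

\begin{proposition}\label{prop:det}
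There is a surjective homomorphism $N_j\to P(W)$.
\end{proposition}

\begin{proof}
For a coherent sheaf $G$ of rank $r$ on $\widetilde W$, put $\det G=(\Lambda^rG)^{**}(E)$. Here $E$ is the divisorial part of the support of the torsion of $G$, counted with generic lengths. Outside a subset of codimension $2$, this is the usual determinant of a coherent sheaf on a smooth space. So it is multiplicative in short exact sequences, by (F4).

Let $Y\subset X$ be a reduced closed subspace of dimension $j$ containing $W$. For a coherent $\cO_Y$-module $F$, let $c(F)\in P(W)$ be the class of $\det(\nu^*F)$. We first check that $c$ is additive.

The map $\widetilde W\to Y$ is an open immersion away from
\[
B=\Supp(\tO_W/\cO_W)\ \cup\ \bigcup_{W'}(W\cap W'),
\]
where $W'$ runs over the other irreducible components of $Y$. Every $(j-1)$-dimensional component of $B$ is tame. Indeed, $\tO_W/\cO_W$ is tame. And if $W\cap W'$ has dimension $j-1$, then $W'$ has dimension $j$, so $W\cap W'$ is the support of the tame sheaf $\cO_W\otimes\cO_{W'}$.

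A short exact sequence $0\to F'\to F\to F''\to0$ on $Y$ pulls back to a right exact sequence. The kernel of $\nu^*F'\to\nu^*F$ is supported over $B$, so its determinant lies in $\Cl^{\mathrm t}(W)$. Hence $c$ is additive. It is compatible with enlarging $Y$. By d\'evissage $K_0(\Coh_j)=\varinjlim_YG_0(Y)$, and we obtain a homomorphism $c\colon K_0(\Coh_j)\to P(W)$.

For $L\in\Cl(W)$, the map $\nu^*\nu_*L\to L$ is surjective, with kernel supported over $\Supp(\tO_W/\cO_W)$. So $c(\nu_*L)$ is the class of $L$, and $c$ is surjective.

It remains to show that $c(F)=0$ for $F\in\cA_j$. Take $Y=W\cup\Supp F$. Filtering by powers of $I_Y$, we may assume that $F$ is an $\cO_Y$-module. Let $r$ be the rank of $\nu^*F$. Then $(\Lambda^r\nu^*F)^{**}=(\Lambda^rF)^{**}$ is tame. The torsion of $\nu^*F$ is the kernel of $F\otimes\tO_W\to F^{**}$. It is tame, so the prime divisors in its support are tame. Thus $\det(\nu^*F)\in\Cl^{\mathrm t}(W)$.
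\end{proof}

Let $\Sigma\subset\Cl(W)$ be the set of those $L$ which receive a nonzero map from a tame sheaf. It is a submonoid. Part (2) of the next lemma says that its image in $P(W)$ has no nontrivial invertible element.

\begin{lemma}\label{lem:units}\leavevmode
\begin{enumerate}
\item If $E$ is an effective divisor and $\cO(E)\in\Cl^{\mathrm t}(W)$, then the components of $E$ are tame.
\item If $L,L'\in\Sigma$ and $L\cdot L'\in\Cl^{\mathrm t}(W)$, then $L\in\Cl^{\mathrm t}(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element $M(E_0)$ of $\Cl^{\mathrm t}(W)$ embeds in a tame element of $\Cl(W)$. Namely, it embeds in $\sHom(I_D^n,M)$, for $D=\nu(\Supp E_0)$ and $n$ large.

(1) Choose such an embedding $\cO(E)\subset M'$. The cokernel of $\tO_W\subset\cO(E)\subset M'$ is tame. Its support has dimension at most $j-1$ and contains $\nu(\Supp E)$. So the components of $E$ are tame.

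(2) Choose such an embedding $L\cdot L'\subset M'$, and nonzero maps $F\to L$ and $F'\to L'$ from tame sheaves. We obtain injections
\[
L\hookrightarrow\sHom(L',M')\hookrightarrow G:=\sHom(F',M').
\]
The sheaf $G$ is tame, and reflexive on $\widetilde W$. The image $J$ of $F\otimes\tO_W\to L\to G$ is tame of rank one. So is its saturation
\[
L_1=\ker\big(G\to(G/J)^{**}\big),
\]
which is reflexive. Since $J\subset L\subset L_1$, we have $L=L_1(-E)$ for an effective divisor $E$ contained in the support of the tame torsion sheaf $L_1/J$. Hence $L\in\Cl^{\mathrm t}(W)$.
\end{proof}

\begin{proposition}\label{prop:subquotients}
Assume that $P(W)$ is a torsion group. Then all subvarieties of $W$ of dimension $j-1$ are tame. Moreover, every subquotient in $\cQ_j$ of a tame $\cO_W$-module is represented by a tame sheaf.
\end{proposition}

\begin{proof}
For a prime divisor $E\subset\widetilde W$, we have $\cO(nE)\in\Cl^{\mathrm t}(W)$ for some $n>0$. So $E$ is tame by Lemma \ref{lem:units}(1). This proves the first assertion.

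Let $\mathscr T\subset\cQ_j$ be the full subcategory of objects isomorphic to tame $\cO_W$-modules. It is closed under tensor products and duals. Lemma \ref{lem:poles} now applies to $W$, so $\mathscr T$ is also closed under kernels and cokernels. It therefore suffices to show that $\mathscr T$ is closed under subobjects.

We recover a subobject from its Pl\"ucker line, as in Chevalley's theorem on algebraic subgroups. Let $F$ be a tame $\cO_W$-module and let $F'\subset F$ have rank $r\geq1$. Put $L=(\Lambda^rF')^{**}$. Choose $n>0$ with $L^n\in\Cl^{\mathrm t}(W)$. Twisting by a divisor does not change an object of $\cQ_j$, so $L^n$ and $L^{-n}$ belong to $\mathscr T$. In $\cQ_j$ we have an inclusion $L\subset\Lambda^rF$, and hence a morphism
\[
F\otimes L^n\longrightarrow F\otimes(\Lambda^rF)^{\otimes n}\longrightarrow\Lambda^{r+1}F\otimes(\Lambda^rF)^{\otimes(n-1)}.
\]
Its kernel is $F'\otimes L^n$, as one checks on a dense Zariski open set where $F'$ is a subbundle of $F$. Its source and target lie in $\mathscr T$. Thus $F'\otimes L^n\in\mathscr T$, and so $F'\in\mathscr T$.
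\end{proof}

\subsection{The Picard group in the complex case}\label{sub:picard}

In case (b) of Theorem \ref{thm:rigidity} we have to exclude that $P(W)$ is a large divisible group. We use the Picard variety of a resolution of $W$, which need not be compact.

\begin{proposition}\label{prop:picard}
Let $X$ be a complex space and let $\cA$ be algebraically parametrized. Assume that $\Hom(P(W),\Z)=0$. Assume also that every simple object of $\cQ_j$ supported on $W$ is a subquotient of a tame $\cO_W$-module. Then $P(W)$ is finite.
\end{proposition}

\begin{proof}
Let $\pi\colon\widehat W\to\widetilde W$ be a resolution, and let $f\colon\widehat W\to X$ be the induced map. Since $\pi$ is an isomorphism over the complement of a subset of codimension at least $2$, the rule $L\mapsto(\pi_*L)^{**}$ defines a surjective homomorphism $\Pic(\widehat W)\to\Cl(W)$. Let $\theta\colon\Pic(\widehat W)\to P(W)$ be the induced surjection. Put
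\[
\widehat\Sigma=\{L\in\Pic(\widehat W):\ \Hom(f^*F,L)\neq0\text{ for some tame }F\}.
\]
This is a submonoid which contains $\cO(E)$ for every effective divisor $E$, and it maps into $\Sigma$. By Lemma \ref{lem:units}(2), the only subgroup of $P(W)$ contained in $\theta(\widehat\Sigma)$ is zero.

\emph{Step 1: every line bundle is a ratio of two elements of $\widehat\Sigma$.}
Let $L\in\Pic(\widehat W)$. The sheaf $f_*L$ has rank one on $W$, so it is simple in $\cQ_j$. By assumption there are a tame $\cO_W$-module $F$ and subsheaves $F_1\subset F_2\subset f^*F$ such that $F_2/F_1$ is isomorphic to $L$ in the category of coherent sheaves on $\widehat W$ modulo torsion sheaves.

For $a=1,2$, let $r_a$ be the rank of $f^*F/F_a$, and let $M_a$ be the reflexive hull of its $r_a$-th exterior power. This line bundle receives a nonzero map from $f^*\Lambda^{r_a}F$, so $M_a\in\widehat\Sigma$. The line bundle $L\otimes M_2\otimes M_1^{-1}$ has a nonzero meromorphic section. Hence it equals $\cO(E_1-E_2)$ with $E_1,E_2$ effective, and
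\[
L=M_1(E_1)\otimes M_2(E_2)^{-1}.
\]

\emph{Step 2: analytic structure of $\widehat\Sigma$.}
Put $V=H^1(\widehat W,\cO)$. Exponentiating the tautological class gives a line bundle on $\widehat W\times V$, whose fibers $L_v$ satisfy $L_{v+v'}=L_v\otimes L_{v'}$. They form the subgroup $\Pic^0\subset\Pic(\widehat W)$. The quotient by $\Pic^0$ embeds in $H^2(\widehat W,\Z)$, so it is finitely generated. We claim that for every line bundle $M$, the set
\[
V(M)=\{v\in V:\ M\otimes L_v\in\widehat\Sigma\}
\]
is a countable union of closed analytic subsets of $V$.

Let $(T,\cF)$ be one of the countably many families parametrizing $\cA$. By Serre duality \cite{RR}, the space $\Hom(f^*\cF_t,M\otimes L_v)$ is dual to
\[
H^j\big(\widehat W,\ f^*\cF_t\otimes M^{-1}\otimes L_v^{-1}\otimes\omega_{\widehat W}\big).
\]
The $j$-th direct image along $\widehat W\times T\times V\to T\times V$ is right exact on coherent sheaves, so it commutes with passage to fibers. Thus the pairs $(t,v)$ for which this space is nonzero form the support of a coherent sheaf on $T\times V$. Since $T$ is compact, their image in $V$ is a closed analytic subset. The claim follows.

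\emph{Step 3: $\widehat\Sigma$ contains a coset of $\Pic^0$.}
Let $M$ run over a countable set of representatives for the cosets of $\Pic^0$. By Step 1, the sets $V(M)-V(M)$ cover $V$. By Step 2, each $V(M)$ is a countable union of locally closed submanifolds. Sard's theorem gives an $M$ and two such submanifolds $A,B\subset V(M)$ for which subtraction $A\times B\to V$ is a submersion at some point $(a,b)$.

This means that $T_aA+T_bB=V$. So addition is also a submersion at $(a,b)$. Since $\widehat\Sigma$ is a monoid, $V(M^2)$ contains $A+B$, and therefore has nonempty interior. By Step 2 and Baire's theorem, $V(M^2)=V$. That is, $M^2\otimes\Pic^0\subset\widehat\Sigma$.

\emph{Step 4: conclusion.}
The group $P(W)/\theta(\Pic^0)$ is finitely generated and has no nonzero map to $\Z$. So it is finite, say of order $e$. The coset $M^{2e}\otimes\Pic^0$ lies in $\widehat\Sigma$, and its image under $\theta$ is the subgroup $\theta(\Pic^0)$. Hence $\theta(\Pic^0)=0$, and $P(W)$ is finite.
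\end{proof}

\subsection{The induction}\label{sub:induction}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
In both cases $\Hom(N(\cA),\Z)=0$. We prove the following statement by descending induction on $j$.
\begin{itemize}
\item[$(\mathrm H_j)$] Every subvariety of dimension at least $j$ is tame, and for $i>j$ every simple object of $\cQ_i$ is represented by a tame sheaf.
\end{itemize}
It holds for $j=\dim X$, because the irreducible components of $X=\Supp\cO_X$ are tame. Assume $(\mathrm H_j)$ with $j\geq1$. By Proposition \ref{prop:levels} we have $N_j\simeq N(\cA)$. In particular,
\begin{equation}\label{eq:nofunctional}
\text{every additive function }\Coh_j\to\Z\text{ which vanishes on }\cA_j\text{ is zero.}
\end{equation}

Let $W$ be a subvariety of dimension $j$, and let $G$ be a simple object of $\cQ_j$ supported on $W$. The Jordan--H\"older multiplicity of $G$ is a nonzero additive function on $\Coh_j$. By \eqref{eq:nofunctional}, $G$ is a composition factor of an object of $\cA_j$. By Lemma \ref{lem:elementary}(4), it is then a subquotient of a tame $\cO_W$-module.

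By Proposition \ref{prop:det}, the group $P(W)$ is a quotient of $N(\cA)$. In case (a) it is therefore torsion. In case (b) it is finite by Proposition \ref{prop:picard}. We can thus apply Proposition \ref{prop:subquotients} to every $W$ of dimension $j$. It shows that every simple object of $\cQ_j$ is represented by a tame sheaf. It also shows that a subvariety of dimension $j-1$ is tame whenever it lies in one of dimension $j$.

Let $Z$ be a subvariety of dimension $j-1$ which lies in no subvariety of dimension $j$. For $F\in\Coh_j$, either $Z\not\subset\Supp F$, or $Z$ is an irreducible component of $\Supp F$. So the generic length of $F$ along $Z$ is finite. It defines an additive function on $\Coh_j$ with value $1$ on $\cO_Z$. By \eqref{eq:nofunctional}, $Z$ is a component of the support of a tame sheaf, and so $Z$ is tame. This proves $(\mathrm H_{j-1})$.

By $(\mathrm H_0)$, every simple object of every $\cQ_i$, including $\cQ_0$, is represented by a tame sheaf. We finish by showing that $\Coh_i\subset\cA$, by ascending induction on $i$.

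Assume that $\Coh_{i-1}\subset\cA$. If a map has kernel and cokernel in $\Coh_{i-1}$, then its source is tame if and only if its target is. So tameness depends only on the isomorphism class in $\cQ_i$. Every object of $\Coh_i$ has a finite filtration whose quotients are simple or zero in $\cQ_i$. These quotients are tame, and $\cA$ is closed under extensions.
\end{proof}

\section{Main theorem}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $X$ be a compact complex space, or a proper rigid analytic space over a field of characteristic $0$. Then $X$ is algebraizable if and only if $G_0(X)$ is of countable type.
\end{theorem}

The remaining step is to pass from algebraic families of sheaves to meromorphic functions on $X$. We do this first. We then treat the abstract Grothendieck group, noncommutative motives and formal schemes.

\subsection{Moishezon spaces}

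\begin{proposition}\label{prop:points}
Suppose that the structure sheaves of the points of $X$ are all members of countably many families. Then $X$ is algebraizable.
\end{proposition}

\begin{proof}
Let $x\in X$, and write its structure sheaf as $\cF_t$ for one of the given families $(T,\cF)$. Let $Y$ be an irreducible component of $\Supp\cF\subset X\times T$ passing through $(x,t)$. The fiber of $Y\to T$ over $t$ is a single point, so $Y$ has the same dimension as its image in $T$. This image is a projective variety by (F1). Hence $Y$ is Moishezon.

Only countably many $Y$ arise in this way. Their images in $X$ are subvarieties, and they cover $X$. An irreducible analytic space is not a countable union of nowhere dense closed analytic subsets. To see this, apply Baire's theorem to the rational points of a polydisc around a smooth point, after a finite extension of $k$ if necessary. Therefore each irreducible component $W$ of $X$ is the image of one of the spaces $Y$.

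By (F5) and Chow's lemma, there is a surjection $g\colon Y'\to W$ from an integral projective variety. Choose one with $\dim Y'$ minimal. If $\dim Y'>\dim W$, then all fibers of $g$ are projective of positive dimension, so they meet every hyperplane section. A component of a hyperplane section then surjects onto $W$, contrary to minimality. Hence $\dim Y'=\dim W$.

Let $h$ be a rational function on $Y'$. The image of its polar locus is nowhere dense in $W$. So multiplication by $h$ is a meromorphic endomorphism of the coherent sheaf $g_*\cO_{Y'}$, which has positive rank on $W$. Its characteristic polynomial has coefficients in $\mathscr M(W)$ and annihilates $h$. Thus the function field of $Y'$ is algebraic over $\mathscr M(W)$, and $W$ is Moishezon. We conclude by (F5).
\end{proof}

The easy direction of the theorem rests on the following standard fact.

\begin{lemma}\label{lem:generator}
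If $X$ is algebraizable, then $\Cohb(X)=\langle G\rangle$ for some object $G$.
\end{lemma}

\begin{proof}
We use induction on $\dim X$. By the filtration of Lemma \ref{lem:elementary}(4), we may assume that $X$ is reduced and irreducible. By Chow's lemma and resolution of singularities, there is a map $\pi\colon Y\to X$ from a smooth projective variety which is an isomorphism away from a nowhere dense reduced closed subspace $Z\subset X$. We have $\Cohb(Y)=\langle G_Y\rangle$ for some $G_Y$ by \cite{BVdB} and GAGA, and $\Cohb(Z)=\langle G_Z\rangle$ by induction.

For a coherent sheaf $F$, the cone of $F\to R\pi_*\pi^*F$ has cohomology supported on $Z$. So it is an iterated extension of shifts of coherent $\cO_Z$-modules. Hence $G=R\pi_*G_Y\oplus G_Z$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ is algebraizable, then $G_0(X)$ is of countable type by Lemma \ref{lem:generator}.

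Conversely, let $S$ be a countable set such that $\langle S\rangle$ spans $G_0(X)\otimes\Q$. Let $\cA$ be the algebraically parametrized closed class given by Proposition \ref{prop:closure}. The class of a complex is the alternating sum of the classes of its cohomology sheaves, so $N(\cA)$ is torsion. By Theorem \ref{thm:rigidity}(a), we have $\cA=\Coh(X)$. Proposition \ref{prop:points} shows that $X$ is algebraizable.
\end{proof}

\subsection{The abstract Grothendieck group of a complex space}

\begin{theorem}\label{thm:complex}
Let $X$ be a compact complex space and let $n\geq2$. Then $X$ is algebraizable if and only if $G_0(X)/n$ is countable.
\end{theorem}

\begin{proof}
Assume that $G_0(X)/n$ is countable. Choose countably many sheaves whose classes generate it. By Proposition \ref{prop:closure}, they lie in an algebraically parametrized closed class $\cA$. Then $N(\cA)=nN(\cA)$, so $\Hom(N(\cA),\Z)=0$. By Theorem \ref{thm:rigidity}(b) and Proposition \ref{prop:points}, $X$ is algebraizable.

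Conversely, assume that $X$ is algebraizable. By Lemma \ref{lem:generator} and Proposition \ref{prop:closure}, the coherent sheaves on $X$ are the members of countably many families. It suffices to show that the members of one family $(T,\cF)$ have only finitely many classes in $G_0(X)/n$.

By Noetherian induction and resolution of singularities, we may assume that $T$ is smooth and connected. We need only consider $t$ in a dense open set over which $\cF$ is flat. For such $t$, the class $[\cF_t]$ is the image of $[k(t)]$ under the homomorphism
\[
K_0(T)\longrightarrow G_0(X),\qquad [E]\longmapsto\big[R\mathrm{pr}_{X*}(\cF\otimes^L\mathrm{pr}_T^*E)\big].
\]
Any two points $t,t'\in T$ lie on the image of a smooth connected projective curve. The Jacobian of this curve is divisible, so $[k(t)]-[k(t')]\in nK_0(T)$. Hence all these members have the same class modulo $n$.
\end{proof}

\subsection{Noncommutative motives}

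Let $\mathscr U$ be the universal localizing invariant commuting with filtered colimits, for small dg categories over a commutative ring. It is symmetric monoidal, and the unit $\mathbf 1$ of its target is compact. For an idempotent complete pretriangulated category $\mathscr C$, one has $\Hom(\mathbf 1,\mathscr U(\mathscr C))=K_0(\mathscr C)$. See \cite{CT11,CT12} for these facts.

\begin{lemma}\label{lem:dualizable}
If $\mathscr U(\mathscr C)$ is dualizable, then $K_0(\langle G\rangle)\to K_0(\mathscr C)$ is surjective for some object $G$.
\end{lemma}

\begin{proof}
Since the unit is compact, every dualizable object is compact. The category $\mathscr C$ is the filtered union of its subcategories $\langle G\rangle$. So the identity of $\mathscr U(\mathscr C)$ factors through some $\mathscr U(\langle G\rangle)$. Now apply $\Hom(\mathbf 1,-)$.
\end{proof}

\begin{theorem}\label{thm:motive}
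For a smooth proper analytic space $X$ over $k$, the following are equivalent.
\begin{enumerate}
\item $X$ is algebraizable.
\item The $k$-linear localizing motive $\mathscr U(\Perf(X))$ is dualizable.
\item A nonzero multiple of $[\cO_\Delta]\in K_0(X\times X)$ is the class of an object in the thick subcategory generated by the external products $E\boxtimes E'$, with $E,E'\in\Perf(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Then $\Perf(X)$ is smooth and proper, by the easy direction of \cite{TV,Mon25}. It is thus a dualizable category, which gives (2). Condition (3) holds by GAGA, since external products generate the perfect complexes on a product of proper algebraic spaces.

Condition (2) implies (1) by Lemma \ref{lem:dualizable} and Theorem \ref{thm:main}.

Assume (3). Taking direct sums, we can write $m[\cO_\Delta]=[K]$ with $m\neq0$ and $K\in\langle E\boxtimes E'\rangle$ for a single pair $E,E'$. Let $\Phi_K$ be the integral functor with kernel $K$. For every perfect complex $F$ we have
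\[
\Phi_{E\boxtimes E'}(F)=R\Gamma(X,F\otimes^LE)\otimes_kE'\in\langle E'\rangle,
\]
because $X$ is proper. Hence $\Phi_K(F)\in\langle E'\rangle$. Since $m[F]=[\Phi_K(F)]$, the group $G_0(X)$ is of countable type. Theorem \ref{thm:main} gives (1).
\end{proof}

\subsection{Formal setting}

Let $\cO_k$ be a complete discrete valuation ring whose fraction field $k$ has characteristic $0$. A proper formal scheme $\mathfrak X$ over $\cO_k$ is \emph{algebraizable} if it is the formal completion of an algebraic space over $\cO_k$. The condition that $G_0(\mathfrak X)$ be of countable type is defined as for analytic spaces, using $\Cohb(\mathfrak X)$.

We use the following result of \cite[\S3.3]{Mon25}, which rests on Artin's theorems on formal modifications \cite{Art}: \emph{a proper formal scheme over $\cO_k$ whose generic fiber $\mathfrak X^{\mathrm{rig}}$ is smooth and algebraizable is itself algebraizable.}

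\begin{theorem}\label{thm:formal}
Let $\mathfrak X$ be a flat proper formal scheme over $\cO_k$ with smooth generic fiber. If $G_0(\mathfrak X)$ is of countable type, then $\mathfrak X$ is algebraizable. In particular, a smooth proper formal scheme $\mathfrak X$ is algebraizable if and only if the $\cO_k$-linear localizing motive of $\Perf(\mathfrak X)$ is dualizable.
\end{theorem}

\begin{proof}
Every coherent sheaf on $\mathfrak X^{\mathrm{rig}}$ has a coherent model on $\mathfrak X$. So the exact functor $\Cohb(\mathfrak X)\to\Cohb(\mathfrak X^{\mathrm{rig}})$ is surjective on Grothendieck groups. It sends $\langle S\rangle$ into the thick subcategory generated by the image of $S$. Hence $G_0(\mathfrak X^{\mathrm{rig}})$ is of countable type. By Theorem \ref{thm:main} the generic fiber is algebraizable, and therefore so is $\mathfrak X$.

Now let $\mathfrak X$ be smooth, so that $\Perf(\mathfrak X)=\Cohb(\mathfrak X)$. If the motive is dualizable, then $G_0(\mathfrak X)$ is of countable type by Lemma \ref{lem:dualizable}, and the first part applies. Conversely, if $\mathfrak X$ is algebraizable, then $\Perf(\mathfrak X)$ is smooth and proper over $\cO_k$ by formal GAGA. So its motive is dualizable.
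\end{proof}

\begin{thebibliography}{Mon26}

\bibitem[Art70]{Art} M.~Artin, \emph{Algebraization of formal moduli II: existence of modifications}, Ann. of Math. 91 (1970).

\bibitem[BH22]{BH} B.~Bhatt and D.~Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).

\bibitem[BS83]{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[BV03]{BVdB} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Cam81]{Cam} F.~Campana, \emph{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981).

\bibitem[CT11]{CT11} D.-C.~Cisinski and G.~Tabuada, \emph{Non-connective $K$-theory via universal invariants}, Compos. Math. 147 (2011).

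\bibitem[CT12]{CT12} D.-C.~Cisinski and G.~Tabuada, \emph{Symmetric monoidal structure on non-commutative motives}, J. K-Theory 9 (2012).

\bibitem[Con99]{Con99} B.~Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[Con10]{Con10} B.~Conrad, \emph{Moishezon spaces in rigid geometry}, preprint, 2010.

\bibitem[Duc18]{Duc} A.~Ducros, \emph{Families of Berkovich spaces}, Ast\'erisque 400 (2018).

\bibitem[Fri67]{Fri} J.~Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967).

\bibitem[GR84]{GR} H.~Grauert and R.~Remmert, \emph{Coherent analytic sheaves}, Springer, 1984.

\bibitem[HL00]{HL} U.~Hartl and W.~L\"utkebohmert, \emph{On rigid-analytic Picard varieties}, J. Reine Angew. Math. 528 (2000).

\bibitem[Kie67]{Kie} R.~Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

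\bibitem[L\"ut74]{Lut} W.~L\"utkebohmert, \emph{Der Satz von Remmert--Stein in der nichtarchimedischen Funktionentheorie}, Math. Z. 139 (1974).

\bibitem[Mon25]{Mon25} M.~Montagnani, \emph{An algebraicity criterion for rigid analytic varieties and formal schemes via perfect complexes}, arXiv preprint, 2025.

\bibitem[Mon26]{Mon26} M.~Montagnani, \emph{Smooth categories in a 6 functor formalism and compact generation for nuclear categories in analytic geometry}, arXiv:2605.21024.

\bibitem[Mum69]{Mum} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).

\bibitem[PY16]{PY} M.~Porta and T.~Y.~Yu, \emph{Higher analytic stacks and GAGA theorems}, Adv. Math. 302 (2016).

\bibitem[Qui73]{Qui} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[RR70]{RR} J.-P.~Ramis and G.~Ruget, \emph{Complexe dualisant et th\'eor\`emes de dualit\'e en g\'eom\'etrie analytique complexe}, Publ. Math. IH\'ES 38 (1970).

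\bibitem[Tem12]{Tem} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).

\bibitem[Tho97]{Tho} R.~W.~Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. 105 (1997).

\bibitem[TV08]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Alg\'ebrisation des vari\'et\'es analytiques complexes et cat\'egories d\'eriv\'ees}, Math. Ann. 342 (2008).

\end{thebibliography}

\end{document}
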